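# Lipschitz Extension in Euclidean Space beyond the Fourth Root

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $e(\ell_2^n)$ be the factor by which Lipschitz constants may have to grow when a Banach-space-valued map is extended from a subset of $n$-dimensional Euclidean space to the whole space. It is known to lie between constant multiples of $n^{1/4}$ and $n^{1/2}$. We show that the exponent $1/4$ is not the right one, by proving that $e(\ell_2^n)\ge n^{7/27-o(1)}$. It follows that general subsets of Euclidean space are harder to extend from than nets are, by a power of the dimension. The main tool is a Hilbertian covering space of the discrete cube, on large balls of which the position in the cube can be approximated by a much more slowly varying function.

&nbsp;

For a metric space $\mathcal M$, let $e(\mathcal M)$ be the infimum of those $K$ such that every $1$-Lipschitz map from a subset of $\mathcal M$ into a Banach space has a $K$-Lipschitz extension to $\mathcal M$. Johnson, Lindenstrauss and Schechtman [JLS] showed that $e(\mathcal M)=O(n)$ for every $n$-dimensional normed space. For Euclidean space the known estimates are
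$$
c\,n^{1/4}\le e(\ell_2^n)\le C\,n^{1/2}. \tag{0.1}
$$
The upper bound is due to Lee and Naor [LN]. The lower bound is due to Mendel and Naor [MN], who built on a construction of Kalton [Ka]. Naor's memoir [N2], which proves that $e(\ell_\infty^n)$ has order $\sqrt n$, gives the history and records the Euclidean case as a longstanding open problem. It matters that the target is arbitrary. There is no loss for Hilbert space targets, by Kirszbraun's theorem, and only a bounded loss for $L_1$ [N3].

The example of Mendel and Naor is a net in a sphere, and maps defined on nets of $\ell_2^n$ do extend with loss $O(n^{1/4})$ (see Section 8). So one may ask whether the lower bound in (0.1) is sharp. Our main result (Theorem 7.1) says that it is not: for each $\varepsilon>0$ and all large $n$,
$$
e(\ell_2^n)\ge n^{7/27-\varepsilon}. \tag{0.2}
$$
Note that $7/27=1/4+1/108$. We do not determine the true order of $e(\ell_2^n)$.

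In Section 1 we use the duality between Lipschitz functions and measures to turn an extension into a rule which replaces each point $x$ of a finite set by a signed measure $\mu_x$, a blurred copy of $x$. Each of our points will carry a large number of signs. Very short moves force $\mu_x$ to forget some of these signs. Two longer kinds of move spread this forgetting to other signs, until so much is forgotten that $\mu_x$ cannot be near $x$. Section 2 supplies the tool for making such an argument with measures which need not be positive.

One of the two longer kinds of move takes place in an auxiliary space. If that space is an ordinary cube, the argument gives only the exponent $1/4$. The gain comes from replacing the cube by a covering space, which is constructed in Sections 3 and 4. Its building blocks are the mod $2$ homology covers used by Arzhantseva, Guentner and Špakula [AGS], and by Ostrovskii [Os], to embed graphs of large girth into Hilbert space and $L_1$. We use many of them at once, tied together along the lines of a finite plane. Sections 5 to 7 contain the example and its analysis, and Section 8 gives some consequences.

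## 1. Recollections on extensions and signed measures

Let $X$ be a finite set with a Hilbertian pseudometric, that is, $d(x,y)=\|\Phi(x)-\Phi(y)\|$ for some map $\Phi$ into a Hilbert space $\mathcal H$. For a signed measure $\mu$ on $X$ we write $\mu(f)$ for the integral of $f$, $|\mu|$ for the variation, and $\|\mu\|_1=|\mu|(X)$.

**1.1 Definition.** Let $K\ge1$. A *$K$-smoothing* of $X$ is a family $(\mu_x)_{x\in X}$ of signed measures on $X$ such that
$$
|\mu_x(f)-\mu_y(f)|\le K\,d(x,y),\qquad |\mu_x(f)-f(x)|\le K
$$
for all $x,y\in X$ and for every $f:X\to\mathbb R$ satisfying $|f(a)-f(b)|\le 1+d(a,b)$ for all $a,b$.

The admissible functions include the $1$-Lipschitz functions. They also include the functions bounded by $1/2$, so that
$$
\|\mu_x-\mu_y\|_1\le 2K\,d(x,y),\qquad \|\mu_x\|_1\le 3K. \tag{1.2}
$$

We obtain smoothings by extending a map into the Kantorovich–Rubinstein, or Arens–Eells, space of measures [KR, AE]. The device of placing a discrete copy of a space beside the space itself is familiar from lower bounds for related problems; compare [CKR, NR].

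**1.3 Proposition.** *There is an absolute constant $C_0$ such that if $n\ge C_0\log(2|X|)$, then $X$ has a $4e(\ell_2^n)$-smoothing.*

*Proof.* In $\mathcal H\oplus\ell_2(X)$ consider the points $x^0=(\Phi(x),0)$ and $x^1=(\Phi(x),\mathbf e_x)$, where the $\mathbf e_x$ are orthonormal. By the Johnson–Lindenstrauss lemma [JL], there is a map $\iota$ from these points into $\ell_2^n$ which multiplies each distance by a factor in $[1,2]$.

Let $Z$ be the space of signed measures on $X$ of total mass $0$, with norm $\sup_f|\nu(f)|$, where $f$ ranges over the admissible functions of Definition 1.1. Fix $o\in X$. For $x\neq y$ we have
$$
\|\delta_x-\delta_y\|_Z\le 1+d(x,y)\le\sqrt2\,\|x^1-y^1\|.
$$
So $\iota(x^1)\mapsto\delta_x-\delta_o$ is $\sqrt2$-Lipschitz, and it has an extension $F:\ell_2^n\to Z$ with Lipschitz constant at most $2e(\ell_2^n)$. Put $\mu_x=\delta_o+F(\iota(x^0))$. Since $\|x^0-y^0\|=d(x,y)$ and $\|x^0-x^1\|=1$, both required inequalities hold. ∎

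## 2. Flows

By a *walk* on $X$ we mean a symmetric stochastic matrix $P$. A pair $(x,x')$ with $P(x,x')>0$ is a *step*, and its length is $d(x,x')$. A *flow* assigns to each step a function $f_{xx'}:X\to\mathbb R$, in such a way that $f_{x'x}=-f_{xx'}$. We call the flow bounded by $B$, or $\Lambda$-Lipschitz, if all these functions are. Its *divergence* is
$$
\operatorname{div}f(x,a)=\sum_{x'}P(x,x')f_{xx'}(a).
$$
Choose $x$ uniformly, and then $x'$ according to $P(x,\cdot)$. By symmetry, any family $(\nu_x)$ of signed measures satisfies
$$
\mathbb E\,\nu_x\big(\operatorname{div}f(x,\cdot)\big)=\tfrac12\,\mathbb E\,(\nu_x-\nu_{x'})(f_{xx'}). \tag{2.1}
$$

Our flows will come only with a lower bound for the divergence. Such a bound cannot be integrated against a signed measure, so we first convert it into an equality.

**2.2 Lemma.** *Let $0<c\le B$, and let $f$ be a $\Lambda$-Lipschitz flow bounded by $B$. There is a $C\Lambda$-Lipschitz flow $J$, bounded by $C$, such that $\operatorname{div}J=1$ wherever $\operatorname{div}f\ge2c$. Here $C$ depends only on $B$ and $c$.*

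*Proof.* Write $\operatorname{div}f=O-I$, where
$$
O(x,a)=\sum_{x'}P(x,x')f_{xx'}^+(a),\qquad I(x,a)=\sum_{x'}P(x,x')f_{x'x}^+(a).
$$
Set
$$
k=\frac{\min\{1,(c^{-1}\operatorname{div}f-1)^+\}}{\max\{O,c\}}.
$$
Where $k\ne0$ we have $O-I>c$, and so $kI\le I/O\le1-c/B$. Hence for each $a$ the operator
$$
(T_au)(x)=k(x,a)\sum_{x'}P(x,x')f^+_{x'x}(a)\,u(x')
$$
has norm at most $1-c/B$ on $\ell_\infty(X)$. Let $u_a=(1-T_a)^{-1}k(\cdot,a)$. Both $T_a$ and $k(\cdot,a)$ are bounded in norm by $C$ and are $C\Lambda$-Lipschitz in $a$. By the resolvent identity the same is true of $u_a$. Define
$$
J_{xx'}(a)=u_a(x)f^+_{xx'}(a)-u_a(x')f^+_{x'x}(a).
$$
If $\operatorname{div}f(x,a)\ge2c$, then $k(x,a)=1/O(x,a)$. Multiplying the equation $u_a(x)-(T_au_a)(x)=k(x,a)$ by $O(x,a)$ gives $\operatorname{div}J(x,a)=1$. ∎

Given a $K$-smoothing and a function $G$ on $X\times X$, we write
$$
\langle G\rangle=\mathbb E\,\mu_x(G(x,\cdot)),\qquad \langle G\rangle_+=\mathbb E\,|\mu_x|(G(x,\cdot)).
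$$

**2.3 Proposition.** *Let $f$ be as in Lemma 2.2, for a walk whose steps have length at most $\ell$. Let $G:X\times X\to[0,1]$ be $\Lambda$-Lipschitz in its second variable, and suppose that $|G(x,a)-G(x',a)|\le\epsilon$ for every step $(x,x')$ and every $a$. Let $\mathcal B$ be the set where $G\neq0$ and $\operatorname{div}f<2c$. Then*
$$
|\langle G\rangle|\le C\big(K\ell\Lambda+K\epsilon+\langle 1_{\mathcal B}\rangle_+\big),
$$
*with $C$ depending only on $B$ and $c$.*

*Proof.* The flow $J'_{xx'}=\frac12(G(x,\cdot)+G(x',\cdot))J_{xx'}$ is $C\Lambda$-Lipschitz. So $|\langle\operatorname{div}J'\rangle|\le CK\ell\Lambda$ by (2.1). We also have $|\operatorname{div}J'-G\operatorname{div}J|\le C\epsilon$ and $|G\operatorname{div}J-G|\le C1_{\mathcal B}$. Now use $\|\mu_x\|_1\le3K$. ∎

## 3. Trails

Let $L\ge2$ and $Q\ge1$ be integers, and let $k$ be the least integer with $2^k\ge4QL^2$. We need a graph in which small sets span few edges. As in [AR], a random Cayley graph will do.

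Choose $g_1,\dots,g_L\in\mathbb F_2^k$ independently and uniformly. They are distinct and non-zero with probability at least $3/4$. For each non-trivial character $\chi$, Hoeffding's inequality gives $|\sum_i\chi(g_i)|\le2\sqrt{kL}$ except with probability $2e^{-2k}$. So we may fix a choice with all these properties. Let $\Gamma$ be the Cayley graph, and give the edge $\{h,h+g_i\}$ the *colour* $i$. Each colour class is a perfect matching.

Call a set $U$ of vertices *small* if $|U|\le2^k/L$. Expanding $1_U$ in characters, we see that the subgraph induced on a small set has average degree at most
$$
L|U|2^{-k}+2\sqrt{kL}\le 1+2\sqrt{kL}.
$$
By repeatedly removing a vertex of least degree, we can orient this subgraph so that all out-degrees are at most $1+2\sqrt{kL}$. We fix such an orientation for each small $U$.

We add sets modulo $2$. A *trail* is a set $c$ of edges whose mod $2$ boundary is $\{0\}+\{h\}$ for some vertex $h=h(c)$, called its *head*. Thus trails are the vertices of the mod $2$ homology cover of $\Gamma$. For a colour $i$, let $c^i$ be the trail obtained by adding to $c$ the edge of colour $i$ at its head. The head then crosses that edge, and $(c^i)^i=c$.

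**3.1 Lemma.** *If two trails $c,c'$ differ only in edges of colour $i$, then $c'=c$ or $c'=c^i$.*

*Proof.* The set $c+c'$ is a matching with boundary $\{h(c)\}+\{h(c')\}$. So it is empty, or it is a single edge joining the two heads. ∎

In a tree, only one edge at each vertex leads towards a given root. The next lemma says that something similar holds on a large ball in the space of trails, although that space has short cycles. Put $\Delta=5+8\sqrt{kL}$.

**3.2 Lemma.** *For each trail $c_0$ there are numbers $\kappa(c,i)\in[0,1]$ such that*

1. *$\kappa(c,i)+\kappa(c^i,i)=1$ for all trails $c$ and colours $i$;*
2. *$\sum_i\kappa(c,i)\le\Delta$ whenever $|c+c_0|\le Q$.*

*Proof.* Let $\Pi$ be a uniformly random set of edges. For a set $z$ of edges, let $U(z)$ consist of the endpoints of the edges in $z\cap\Pi$, together with their neighbours. If $|z|\le Q$ then $|U(z)|\le2Q(L+1)$, so $U(z)$ is small.

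We define $\kappa$ one pair $\{c,c^i\}$ at a time. Let $f$ be the edge in which the two trails differ, and let $\bar z=(c+c_0)\setminus\{f\}$. This set is the same for both trails. Exactly one of the two differs from $c_0$ at $f$. Call it the *long* one, and let $v$ be its head.

- (a) If $|\bar z|>Q$, give both trails the value $1/2$.
- (b) If $|\bar z|\le Q$ and $v$ meets no edge of $\bar z$, give the long trail the value $1$ and the other the value $0$.
- (c) Otherwise, let $\mathcal E$ be the event that $f\notin\Pi$ and $v$ meets an edge of $\bar z\cap\Pi$. It has probability at least $1/4$. On $\mathcal E$ both ends of $f$ lie in the small set $U(\bar z)$. Give each of the two trails the conditional probability, given $\mathcal E$, that $f$ points away from its head in the orientation fixed for $U(\bar z)$.

Property 1 is clear. Now suppose that $z=c+c_0$ has at most $Q$ edges. Then case (a) does not occur for $c$. Case (b) contributes to $\sum_i\kappa(c,i)$ only when $f$ is the sole edge of $z$ at $h(c)$, so it contributes at most $1$.

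In case (c) we have $U(\bar z)=U(z)$ on $\mathcal E$. Hence $\kappa(c,i)$ is at most $4$ times the probability that $f$ is an edge of the subgraph on $U(z)$ and points away from $h(c)$. Summing over $i$ gives at most $4(1+2\sqrt{kL})$. ∎

## 4. A covering space of the cube

Let $q\ge L$ be a power of $2$, and identify the $L$ colours with distinct elements of $\mathbb F_q$. A *letter* is a pair $e=(i,\xi)$, where $i$ is a colour and $\xi\in\mathbb F_q$. There are $M=Lq$ letters. A *line* is the graph, over the set of colours, of an affine function on $\mathbb F_q$. There are $q^2$ lines, and each contains one letter of each colour. Each letter lies on $q$ lines, and two letters lie on at most one common line.

Let $Y$ be the set of all $y=(b,(c_\pi))$, where $b=b(y)\in\{0,1\}^M$ is indexed by letters and $c_\pi$ is a trail for each line $\pi$, subject to the following condition:

> if $e\in\pi$ has colour $i$, then the number of edges of colour $i$ in $c_\pi$ has parity $b_e$.

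For a letter $e$ of colour $i$, let $y^e$ be obtained from $y$ by flipping $b_e$ and replacing $c_\pi$ by $c_\pi^i$ for all $\pi\ni e$. This is an involution of $Y$. The *record* of $e$ in $y$ consists of $b_e$ together with the colour-$i$ parts of all the trails $c_\pi$ with $\pi\ni e$. Set
$$
\varrho(y,y')=\#\{e:\text{ the records of } e \text{ in } y \text{ and } y' \text{ differ}\}+\frac1q\sum_\pi|c_\pi+c'_\pi|.
$$
This is a weighted Hamming distance, so $\sqrt\varrho$ is Hilbertian. We have $\varrho(y,y^e)=2$.

We write $|\cdot|_2$ for Euclidean norms. The *width* of a finite subset $T$ of a Euclidean space is $\mathbb E\max_{\xi\in T}\gamma\cdot\xi$, where $\gamma$ is a standard Gaussian vector. As $y'$ ranges over a $\varrho$-ball of radius $S$, with $2\le S\le M$, the positions $b(y')$ form a set of width at least a constant times $S$. The following proposition provides a substitute for $b$ which does much better.

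**4.1 Proposition.** *For each $y_0\in Y$ there is a map $\hat b:Y\to[0,1]^M$ such that, for all $y\in Y$ and $S\ge1$:*

1. *$|\hat b(y)-b(y)|_2^2\le q\Delta+L\varrho(y,y_0)/Q$;*
2. *the set $\{\hat b(y'):\varrho(y,y')\le S\}$ has width at most $C\sqrt{\log M}\,(S\sqrt M+S^2L)/q$, where $C$ is absolute.*

*Proof.* For each line $\pi$ take $\kappa_\pi$ from Lemma 3.2, with $c_0$ the trail of $y_0$ on $\pi$. For $e\in\pi$ of colour $i$, put
$$
\hat b^\pi_e=(1-\kappa_\pi(c_\pi,i))\,b_e+\kappa_\pi(c_\pi,i)\,(1-b_e),
$$
and put $\hat b^\pi_e=0$ for $e\notin\pi$. By the parity condition, the vector $\hat b^\pi$ depends only on $c_\pi$. Define $\hat b=\frac1q\sum_\pi\hat b^\pi$.

We have
$$
|\hat b-b|_2^2\le|\hat b-b|_1=\frac1q\sum_\pi\sum_i\kappa_\pi(c_\pi,i).
$$
On at most $q\varrho(y,y_0)/Q$ lines do the trails of $y$ and $y_0$ differ in more than $Q$ edges. The inner sum is at most $L$ for these lines and at most $\Delta$ for the others. This proves 1.

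For 2, let $\xi_e=\hat b(y^e)-\hat b(y)$. The $e$-th coordinate of $\xi_e$ is zero, by property 1 of Lemma 3.2. Any other coordinate is affected by at most one line, so it has size at most $1/q$. Thus $|\xi_e|_2\le\sqrt M/q$.

Suppose that $\varrho(y,y')\le S$. Let $J$ be the set of letters whose records differ, so that $|J|\le S$. Let $J_0\subseteq J$ be the set where $b$ and $b'$ differ. We split
$$
\hat b(y')-\hat b(y)-\sum_{e\in J_0}\xi_e \tag{4.2}
$$
into the contributions of the individual lines.

A line missing $J$ contributes nothing. Suppose that $\pi\cap J=\{e\}$, where $e$ has colour $i$. By Lemma 3.1 and the parity condition, $c'_\pi=c^i_\pi$ if $e\in J_0$, and $c'_\pi=c_\pi$ otherwise. So this line too contributes nothing. A line meeting $J$ in $p\ge2$ letters contributes at most $(1+p)L/q\le3\binom p2L/q$ in $\ell_1$-norm. Since two letters lie on at most one line, (4.2) has $\ell_1$-norm at most $2S^2L/q$. Therefore
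$$
\gamma\cdot(\hat b(y')-\hat b(y))\le S\max_e|\gamma\cdot\xi_e|+\frac{2S^2L}{q}\max_e|\gamma_e|.
$$
The right side does not depend on $y'$, and taking expectations proves 2. ∎

## 5. The example

Fix $0<\delta<10^{-3}$. From now on $n$ is large, constants may depend on $\delta$, and all estimates are uniform in the points involved.

Let $w$ be the least power of $2$ with $w\ge n^\delta$. Put $L=w^5$, and let $q$ be the greatest power of $2$ with $q\le n^{8/27}L^{-4}$. Set
$$
M=Lq,\qquad t=w^2q^{1/2},\qquad S=w^{-2}q^{3/4},\qquad s=Mw,\qquad j=\lceil2/\delta\rceil,
$$
$$
N=\lfloor n/(8^js^2w)\rfloor,\qquad m=8^js^2N,\qquad K_0=m^{1/4}(S/t)^{1/8}.
$$
Then $N\ge n^{11/27}$ and $n/(2w)\le m\le n/w$. Since $K_0=m^{1/4}q^{1/32}w^{-1/2}$, we have
$$
C^{-1}n^{7/27}w^{-11/8}\le K_0\le n^{7/27}. \tag{5.1}
$$
We will also use
$$
\frac{t^2}{M}=\frac{S^2L}{qt}=\frac1w,\qquad \frac S{t^2}\le\frac1w,\qquad \frac{S\sqrt M}{qt}\le\frac1w. \tag{5.2}
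$$

Our three walks will have steps of lengths about
$$
\ell_0=1/K_0,\qquad \ell_1=(tS)^{-1/4},\qquad \ell_2=K_0/\sqrt m.
$$
These satisfy $\ell_2\le\ell_1\le1$, and the value of $K_0$ is chosen so that
$$
\lambda_1:=K_0\ell_1=\ell_0\sqrt{m/t},\qquad \lambda_2:=K_0\ell_2=\ell_1\sqrt S. \tag{5.3}
$$

We take $Y$ as in Section 4, with $Q=\lceil L\sqrt n\,q^{-5/16}\rceil$. Then $k=O(\log n)$, so $\Delta\le w^3$. Also $K_0^2/\ell_1^2\le\sqrt n\,q^{11/16}\le qQ/L$. Thus Proposition 4.1 and (5.2) give
$$
|\hat b(y)-b(y)|_2^2\le 2t^2/w\quad\text{if}\quad\ell_1^2\varrho(y,y_0)\le K_0^2, \tag{5.4}
$$
$$
\operatorname{width}\{\hat b(y'):\varrho(y,y')\le S\}=o(t). \tag{5.5}
$$
Since $2^k\le8QL^2$, we also have
$$
\log|Y|\le M+q^22^kL\le C\sqrt n\,q^{27/16}L^4=o(n). \tag{5.6}
$$

Next we need a sparse hypergraph. Write $[M]=\{1,\dots,M\}$.

**5.7 Lemma.** *There is a list of $s^2$ tuples in $[M]^j$ such that:*

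1. *in each coordinate, each value occurs at most $2s^2/M$ times;*
2. *if $V_1,\dots,V_j\subseteq[M]$ each have at most $M/\sqrt w$ elements, then fewer than $M$ members of the list lie in $V_1\times\dots\times V_j$.*

*Proof.* Choose the tuples independently and uniformly. Property 1 holds with probability $1-o(1)$, by Chernoff's bound. For given $V_1,\dots,V_j$, the expected number of tuples in the product is at most $s^2w^{-j/2}\le1$. So there are $M$ or more with probability at most $1/M!$. There are at most $2^{jM}=o(M!)$ choices of the sets. ∎

Let $\mathbb T=\mathbb R/\mathbb Z$. We use the following terms.

- A *phase* is an element of $\frac18\mathbb Z/\mathbb Z$.
- A *row* is a triple $(l,u,\varphi)$ with $l\in[j]$, $u\in[M]$ and $\varphi$ a phase.
- A *type* $\tau$ is a member $(u_1,\dots,u_j)$ of our list together with phases $\varphi_1,\dots,\varphi_j$. It *belongs* to the $j$ rows $r_l(\tau)=(l,u_l,\varphi_l)$. There are $8^js^2$ types, and $\operatorname{avg}_\tau$ denotes the average over them.
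- A *site* is a pair $(i,\tau)$ with $i\in[N]$. It belongs to the same rows as $\tau$. There are $m$ sites.

A point $x$ of our set $X$ consists of elements $y_1,\dots,y_j$ of $Y$ and, at each site, a *sign* $v_{i\tau}\in\{\pm1\}$ and a *dial* $\eta_{i\tau}\in\frac1s\mathbb Z/\mathbb Z$.

Let $\mathsf H$ be an $M\times M$ Hadamard matrix with columns indexed by letters, so that $|\mathsf Hb|_2^2=M|b|_2^2$. The *angle* of the row $r=(l,u,\varphi)$ at $x$ is
$$
\theta_r(x)=\varphi+t^{-1}(\mathsf Hb(y_l))_u\in\mathbb T.
$$
Let $\psi(\theta)$ be the distance in $\mathbb T$ from $\theta$ to $[-\frac18,\frac18]$. To each pattern of signs on the sites of a row $r$ assign a unit vector, with different patterns receiving orthogonal vectors. Let $\mathbf v_r$ be the vector for the pattern which $x$ has. With primes referring to $x'$, define
$$
\begin{aligned}
d(x,x')^2={}&\ell_0^2\sum_{i,\tau}|v_{i\tau}-v'_{i\tau}|^2+\ell_1^2\sum_l\varrho(y_l,y'_l)\\
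&+\frac{t^2\ell_1^2}{M}\sum_r\big\|\psi(\theta_r)\mathbf v_r-\psi(\theta'_r)\mathbf v'_r\big\|^2
+\ell_2^2\sum_{i,\tau}\big|\psi(\eta_{i\tau})v_{i\tau}-\psi(\eta'_{i\tau})v'_{i\tau}\big|^2.
\end{aligned}\tag{5.8}
$$
This metric is Hilbertian. By (5.6), and since $m\log(2s)=o(n)$, we have $\log|X|=o(n)$.

## 6. Three walks

Put $K=K_0/w^2$ and $\rho=K_0/w$. Throughout this section we suppose that $X$ has a $K$-smoothing.

Fix a smooth function $\alpha\ge0$ on $\mathbb T$, of integral $1$, which is supported in $[-\frac18,\frac18]$ and is positive on $[-\frac1{16},\frac1{16}]$. Let $\beta(\theta)=\alpha(\theta-\frac12)$. Then $\psi=0$ on the support of $\alpha$, while $\psi\ge\frac14$ on the support of $\beta$.

For $(x,a)\in X\times X$ let $z_{i\tau}=v_{i\tau}(x)v_{i\tau}(a)$. We measure how well $a$ remembers the signs of $x$ by
$$
p_\tau=\frac1N\sum_i\alpha(\eta_{i\tau}(x))\,z_{i\tau},\qquad
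R_l=\operatorname{avg}_\tau\Big(p_\tau^2\prod_{l'>l}\alpha(\theta_{r_{l'}(\tau)}(x))\Big)\quad(0\le l\le j).
$$
These functions are bounded by a constant, and $R_j=\operatorname{avg}_\tau p_\tau^2$. From the first term of (5.8),
$$
\operatorname{avg}_\tau\big|p_\tau(x,a)^2-p_\tau(x,a')^2\big|\le\frac{C\,d(a,a')^2}{\ell_0^2m}=\frac{C\,d(a,a')^2}{t\lambda_1^2}. \tag{6.1}
$$
In using this we note that a function bounded by a constant, whose increments are at most $Cd^2/\lambda^2$, is $C'/\lambda$-Lipschitz.

The first walk shows that the signs which are cheap to flip are forgotten.

**6.2 Lemma.** *$\langle R_0\rangle_+=o(1)$.*

*Proof.* Let $A_{i\tau}=\alpha(\eta_{i\tau}(x))\prod_{l=1}^j\alpha(\theta_{r_l(\tau)}(x))$. Consider the walk which picks a site uniformly, flips its sign if $A_{i\tau}\neq0$, and otherwise stays put. Only the first term of (5.8) sees such a flip, so the steps have length at most $2\ell_0$.

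Let $p^{(i)}_\tau$ be $p_\tau$ with its $i$-th term omitted. Then $f_{xx'}=A_{i\tau}z_{i\tau}p^{(i)}_\tau$ is a bounded flow, and $\operatorname{div}f=R_0+O(1/N)$. Apply (2.1) to the measures $|\mu_x|$, which also satisfy (1.2). We obtain $\langle R_0\rangle_+\le CK(\ell_0+1/N)=o(1)$. ∎

The *letter walk* picks $l\in[j]$ and a letter $e$ uniformly, and replaces $y_l$ by $y_l^e$. This moves $8M$ angles by $1/t$ each. So its steps have length at most $\sqrt{10}\,\ell_1$. It leaves every $p_\tau$ unchanged.

**6.3 Lemma.** *For the letter walk there is a flow $f$, bounded by $C$ and $C/\lambda_1$-Lipschitz, such that $\operatorname{div}f=(R_j-R_0)/j+o(1)$.*

*Proof.* Choose a smooth $\zeta$ on $\mathbb T$ with $\zeta''=2(1-\alpha)$, and set
$$
\Theta_l(x,a)=t^2\operatorname{avg}_\tau\Big(p_\tau^2\,\zeta(\theta_{r_l(\tau)}(x))\prod_{l'>l}\alpha(\theta_{r_{l'}(\tau)}(x))\Big).
$$
The step $(l,e)$ changes $\theta_{(l,u,\varphi)}$ by $\pm\mathsf H_{ue}/t$, with a sign which does not depend on $u$ or $\varphi$. It changes no other angle. By Taylor's formula,
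$$
\Theta_l(x',a)-\Theta_l(x,a)=\pm t\sum_u\mathsf H_{ue}\,\xi_u+(R_l-R_{l-1})(x,a)+O(1/t). \tag{6.4}
$$
Here the numbers $\xi_u$ do not depend on $e$, and $|\xi_u|\le C/M$ by property 1 of Lemma 5.7. The mean square over $e$ of the first term on the right is thus $t^2|\xi|_2^2\le Ct^2/M=o(1)$.

Let $B$ be a constant bounding all $|R_l-R_{l-1}|$, and let $f_{xx'}$ be the left side of (6.4) truncated to $[-B,B]$. Truncation does not increase the distance to $R_l-R_{l-1}$. Averaging over $l$ and $e$ therefore gives the stated divergence.

Finally, the left side of (6.4) is an average of the $p_\tau^2$ with coefficients which are $O(t)$ and do not depend on $a$. By (6.1) its increments in $a$ are at most $Cd^2/\lambda_1^2$. This gives the Lipschitz bound for $f$. ∎

The *dial walk* picks $i\in[N]$ uniformly, picks independent uniform signs $\sigma_\tau$, and adds $\sigma_\tau/s$ to $\eta_{i\tau}$ for every type $\tau$. Its steps have length at most $8^{j/2}\ell_2$.

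Call $x$ *typical* if $\frac1N\sum_i\beta(\eta_{i\tau}(x))\ge\frac12$ for all $\tau$. The mean of $\beta$ on $\frac1s\mathbb Z/\mathbb Z$ is $1+o(1)$. So by Hoeffding's inequality, the proportion of points which are not typical is at most $ne^{-N/C}$.

The next lemma is the only place where the covering space is used.

**6.5 Lemma.** *There are constants $\omega_0,\epsilon_0>0$ and, for the dial walk, a flow $f$, bounded by $C$ and $C/\lambda_2$-Lipschitz, such that $\operatorname{div}f(x,a)\ge\omega_0/2$ whenever*
$$
x\text{ is typical},\qquad d(x,a)\le\rho,\qquad R_j(x,a)\le3\epsilon_0. \tag{6.6}
$$

*Proof.* Given $x$, apply Proposition 4.1 for each $l$ with $y_0=y_l(x)$. Write $\hat b_l(a)$ for the value of the resulting map at $y_l(a)$. For $r=(l,u,\varphi)$ set
$$
\hat\theta_r(a)=\varphi+t^{-1}(\mathsf H\hat b_l(a))_u,\qquad \omega_\tau(a)=\prod_{l=1}^j\beta(\hat\theta_{r_l(\tau)}(a)).
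$$
For each member of our list, some choice of phases puts all $j$ of these angles within $\frac1{16}$ of $\frac12$. Hence $\operatorname{avg}_\tau\omega_\tau(a)\ge\omega_0$ for a constant $\omega_0>0$.

Choose a smooth $\phi$ on $\mathbb T$ with $\phi''=2(\beta-\alpha)$. For the step $(i,\sigma)$, with the dials evaluated at $x$, put
$$
F_{xx'}(a)=\sum_\tau\omega_\tau(a)\,z_{i\tau}\,D_\tau,
$$
where
$$
D_\tau=\phi(\eta_{i\tau}+\sigma_\tau/s)-\phi(\eta_{i\tau})
=\frac{\sigma_\tau\phi'(\eta_{i\tau})}s+\frac{(\beta-\alpha)(\eta_{i\tau})}{s^2}+O(s^{-3}). \tag{6.7}
$$
A step changes neither $\omega_\tau$ nor $z_{i\tau}$, so $F$ is a flow. By (6.7), $\mathbb E_\sigma F_{xx'}(a)^2\le C$, and
$$
\operatorname{div}F=8^j\operatorname{avg}_\tau\omega_\tau(\bar p_\tau-p_\tau)+o(1),\qquad
\bar p_\tau=\frac1N\sum_i\beta(\eta_{i\tau})z_{i\tau}.
$$

Assume (6.6). Each site with $\beta(\eta_{i\tau})\ne0$ and $z_{i\tau}=-1$ contributes at least $\ell_2^2/16$ to $d(x,a)^2$. There are thus at most $16\rho^2/\ell_2^2=16m/w^2$ such sites. Since $x$ is typical, it follows that $\operatorname{avg}_\tau\omega_\tau\bar p_\tau\ge\omega_0/2-o(1)$. On the other hand, $|\operatorname{avg}_\tau\omega_\tau p_\tau|\le C\sqrt{R_j}\le\omega_0/4$ if $\epsilon_0$ is small enough. So for large $n$,
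$$
\operatorname{div}F(x,a)\ge\omega_0. \tag{6.8}
$$

We will replace $F$ by a flow with the required Lipschitz constant. Let $\mathcal N=\{a':d(a,a')\le\lambda_2\}$. We claim that if $d(x,a)\le\rho$, then for each $i$,
$$
\mathbb E_\sigma\max_{a'\in\mathcal N}|F_{xx'}(a')-F_{xx'}(a)|=o(1). \tag{6.9}
$$
Write $z'_{i\tau}=v_{i\tau}(x)v_{i\tau}(a')$. The difference in (6.9) is $\mathrm I+\mathrm{II}$, where
$$
\mathrm I=\sum_\tau(\omega_\tau(a')-\omega_\tau(a))\,z_{i\tau}D_\tau,\qquad
\mathrm{II}=\sum_\tau\omega_\tau(a')\,(z'_{i\tau}-z_{i\tau})D_\tau.
$$

We begin with $\mathrm I$. By property 1 of Lemma 5.7 and the orthogonality of $\mathsf H$, any $a',a''$ satisfy
$$
\frac1{s^2}\sum_\tau|\omega_\tau(a')-\omega_\tau(a'')|^2\le\frac C{t^2}\sum_l|\hat b_l(a')-\hat b_l(a'')|_2^2.
$$
For $a'\in\mathcal N$ we have $\varrho(y_l(a),y_l(a'))\le S$, by (5.3). The Sudakov–Fernique inequality [Ve, Theorem 7.2.11] says that a $1$-Lipschitz image of a finite Euclidean set has width at most that of the set. Together with (5.5), this shows that
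$$
T=\{s^{-1}(\omega_\tau(a')-\omega_\tau(a))_\tau:a'\in\mathcal N\}
$$
has width $o(1)$. The same holds for the set $T'$ obtained from $T$ by multiplying the coordinates by the bounded numbers $z_{i\tau}\phi'(\eta_{i\tau})$. By (6.7) and the Cauchy–Schwarz inequality,
$$
\max_{\mathcal N}|\mathrm I|\le\max_{\xi\in T'}|\sigma\cdot\xi|+C\max_{\xi\in T}|\xi|_2.
$$
Both sets contain $0$, and Rademacher averages are at most $\sqrt{\pi/2}$ times Gaussian ones. So the expectation of the right side is at most a constant times the sum of the two widths, which is $o(1)$.

We turn to $\mathrm{II}$. Fix $a'\in\mathcal N$, and suppose that $\tau$ contributes to it. Let $r=(l,u,\varphi)$ be any of the $j$ rows of $\tau$. Then $a$ and $a'$ have different sign patterns on $r$, and $\hat\theta_r(a')$ lies in the support of $\beta$. So one of two things happens.

- We have $|(\mathsf H(\hat b_l(a')-b(y_l(a'))))_u|>t/8$. Since $d(x,a')\le\rho+\lambda_2\le K_0$, we may apply (5.4). For each $l$, this happens for at most $128M/w$ values of $u$.
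- We have $\psi(\theta_r(a'))\ge\frac18$. Then $r$ contributes at least $t^2\ell_1^2/(64M)$ to $d(a,a')^2$, which is at most $S\ell_1^2$. This happens for at most $64MS/t^2\le64M/w$ rows.

Thus the tuples of the contributing types all lie in one product $V_1\times\dots\times V_j$, with $|V_l|\le192M/w\le M/\sqrt w$. By Lemma 5.7, fewer than $8^jM$ types contribute. Hence $|\mathrm{II}|\le CM/s=o(1)$, and (6.9) is proved.

Finally, let $\bar F$ be $F$ truncated to $[-B,B]$. By the second moment bound, this changes the divergence by at most $C/B$. Choose the constant $B\ge\omega_0$ so that this is at most $\omega_0/4$. With $\Lambda=2B/\lambda_2$, define
$$
f_{xx'}(a)=\tfrac12\min_{a'\in X}\big(\bar F_{xx'}(a')+\Lambda d(a,a')\big)+\tfrac12\max_{a'\in X}\big(\bar F_{xx'}(a')-\Lambda d(a,a')\big).
$$
This is a $\Lambda$-Lipschitz flow bounded by $B$. Both extrema are attained in $\mathcal N$. So under (6.6), the estimate (6.9) gives $\operatorname{div}f=\operatorname{div}\bar F+o(1)$. The lemma now follows from (6.8). ∎

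Had we used $b$ in place of $\hat b$, the estimate (5.5) would have required $S$ to be smaller than $t$. Then $K_0$ would not have exceeded $m^{1/4}$.

## 7. The lower bound

We can now combine the three walks.

**7.1 Theorem.** *For every $\varepsilon>0$ and all sufficiently large $n$, we have $e(\ell_2^n)\ge n^{7/27-\varepsilon}$.*

*Proof.* We show that for large $n$ the set $X$ has no $K$-smoothing, where $K=K_0/w^2$. Suppose that it has one. Let $\chi(x,a)=(1-d(x,a)/\rho)^+$. This function is $1/\rho$-Lipschitz in each variable and equals $1$ on the diagonal. So by Definition 1.1,
$$
\langle\chi\rangle\ge1-K/\rho=1-1/w. \tag{7.2}
$$
Let $g$ be the continuous function which is $1$ on $[0,2\epsilon_0]$, is $0$ on $[3\epsilon_0,\infty)$, and is affine in between. Write $\chi=G_1+G_2$, where
$$
G_1=\chi\cdot(1-g(R_j)),\qquad G_2=\chi\cdot g(R_j).
$$
By (6.1), both functions are $(C/\lambda_1+1/\rho)$-Lipschitz in $a$.

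Apply Proposition 2.3 to $G_1$, with the letter walk and the flow of Lemma 6.3. A step changes $G_1$ by at most $C\ell_1/\rho$. If $G_1\ne0$ and $R_0\le\epsilon_0$, then $\operatorname{div}f\ge\epsilon_0/(2j)$. So we may take $c=\epsilon_0/(4j)$, and then $1_{\mathcal B}\le R_0/\epsilon_0$. By (5.3) and Lemma 6.2,
$$
|\langle G_1\rangle|\le C\Big(\frac K{K_0}+\frac K\rho+\langle R_0\rangle_+\Big)=o(1).
$$

Apply the same proposition to $G_2$, with the dial walk, the flow of Lemma 6.5, and $c=\omega_0/4$. A step changes each $p_\tau$ by at most $C/N$, so it changes $G_2$ by at most $C(\ell_2/\rho+1/N)$. The set $\mathcal B$ contains no pair whose first member is typical. Using (5.3) and $\ell_2\le\ell_1\le1$, we obtain
$$
|\langle G_2\rangle|\le C\Big(\frac K{K_0}+\frac K\rho+\frac KN+Kne^{-N/C}\Big)=o(1).
$$
These two estimates contradict (7.2).

Since $\log|X|=o(n)$, Proposition 1.3 now gives $4e(\ell_2^n)>K_0/w^2$. By (5.1), it follows that $e(\ell_2^n)\ge n^{7/27-4\delta}$ for large $n$. As $\delta$ can be taken as small as we wish, the theorem is proved. ∎

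## 8. Finite sets, nets, and a question

The proof of Proposition 1.3 can be carried out in Hilbert space itself, without reducing the dimension. The set from which we extend has $|X|\le e^n$ points. So we have:

**8.1 Corollary.** *For every $\varepsilon>0$ and all large $p$, there is a $1$-Lipschitz map from a set of at most $p$ points of $\ell_2$ into a finite-dimensional normed space, every extension of which to $\ell_2$ has Lipschitz constant at least $(\log p)^{7/27-\varepsilon}$.*

By a theorem of Figiel, Lindenstrauss and Milman [FLM], an $n$-dimensional space with bounded cotype $2$ constant has a subspace of dimension proportional to $n$ which is $2$-isomorphic to a Euclidean space. So (0.2) holds for these spaces too, and in particular for $\ell_p^n$ with $1\le p\le2$.

For comparison, we recall why nets cannot give such a bound. The argument is a Gaussian form of the one behind Bourgain's almost extension theorem [Bo]; see also [N1].

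Let $A\subseteq\ell_2^n$ be $1$-separated, with every point of $\ell_2^n$ within distance $1$ of $A$. Let $\pi$ be a Borel nearest-point map onto $A$, and let $f:A\to Z$ be $1$-Lipschitz. Put $F_0(x)=\mathbb Ef(\pi(x+\sigma\gamma))$. For each functional $\lambda$ of norm $1$, the function $\lambda\circ f\circ\pi$ is within $1$ of a $1$-Lipschitz extension of $\lambda\circ f$. Hence $F_0$ is $(1+1/\sigma)$-Lipschitz, and on $A$ it is within $1+\sigma\sqrt n$ of $f$. With $\sigma=n^{-1/4}$, the map
$$
F_0(x)+\sum_{a\in A}(1-2|x-a|_2)^+\,(f(a)-F_0(a))
$$
is then an $O(n^{1/4})$-Lipschitz extension of $f$. Thus Theorem 7.1 shows that in Euclidean space nets are not the worst sets from which to extend.

We have not tried to optimize the construction, and we see no reason for $7/27$ to be the correct exponent.

**8.2 Question.** Is there a $\theta<1/2$ such that $e(\ell_2^n)=O(n^\theta)$?
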